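\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Pe}{P_{\mathrm e}}
\newcommand{\Rcr}{R_{\mathrm{cr}}}
\newcommand{\Ecr}{E_{\mathrm{cr}}}
\newcommand{\RKL}{R_{\mathrm{KL}}}
\newcommand{\erc}{\epsilon_{\mathrm{rc}}}
\newcommand{\ecp}{\epsilon_{\mathrm{cp}}}
\newcommand{\eu}{\epsilon_{\mathrm{u}}}
\newcommand{\eo}{\epsilon_{\circ}}
\newcommand{\gE}{\gamma_{\mathrm E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\mmse}{mmse}

\begin{document}
\title{Exact Error Probability Asymptotics for Gaussian Channels under Equal, Maximal and Average Power Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
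\maketitle

\begin{abstract}
This paper determines the minimum error probability of block codes on the additive white Gaussian noise channel up to a factor $1+o(1)$. Under equal, maximal and average power constraints, it is asymptotic to the error probability of a random spherical codebook. This holds for every rate below capacity and above an explicit threshold that is smaller than the critical rate. For a fixed error probability, the largest codebook size is also determined up to a factor $1+o(1)$ under the three constraints. The converse bounds are strictly stronger than the cone-packing and meta-converse bounds. They follow from a sharp inequality for the overlap of spherical caps and from the asymptotic tightness of the union bound below the critical rate.
\end{abstract}

\section{Introduction}
A codebook for the additive white Gaussian noise (AWGN) channel is usually required to satisfy one of three conditions: all codewords have the same energy (equal power constraint), no codeword exceeds a given energy (maximal power constraint), or the mean energy does not exceed it (average power constraint). We ask for the smallest error probability in each case, including its multiplicative constant.

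In 1959, Shannon placed the error probability of the best equal-power code between a cone-packing bound and a random-coding bound~\cite{Shannon59}. Between the critical rate and capacity the two bounds have the same exponent and the same polynomial factor, but different constants (see also~\cite{Nak}). Hypothesis testing does not remove this gap, because the meta-converse of Polyanskiy, Poor and Verd\'u~\cite{PPV}, once optimized, equals the cone-packing bound~\cite{Pol13}. Vazquez-Vilar~\cite[Ths.~3 and~4]{VV} solved the minimization over inputs in the meta-converse under maximal and average power constraints for a Gaussian auxiliary distribution. The resulting bounds avoid the loss of Shannon's reductions between constraints, and they lie below the cone-packing bound.

Less is known below the critical rate. Following~\cite{ABL}, Barg and McGregor~\cite{BM} showed that the random-coding exponent remains tight on an interval of such rates; see also~\cite{BHL}. The largest such interval that we know of is given by Burnashev~\cite{Bur}. These results concern only the exponent.

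For a fixed error probability, the logarithm of the largest codebook size is known up to $O(1)$ under a maximal power constraint~\cite{PPV,TT}. Yavas, Kostina and Effros~\cite{YKE} obtained the skewness term from the bounds of~\cite{Shannon59,VV}, with upper and lower estimates that differ in the constant term. Under an average power constraint, the expansion of Yang, Caire, Durisi and Polyanskiy~\cite{YCDP} has remainder $o(\sqrt n)$, where $n$ is the blocklength.

We close these gaps by improving the converse bounds. The contributions are as follows.
\begin{enumerate}
\item In high dimension, small spherical caps of nearly equal size overlap at least as much as independently placed caps (Theorem~\ref{thm:caps}). In particular, $N$ caps of measure $1/N$ cover at most a fraction $1-1/e+o(1)$ of the sphere, which answers a question of Hoehner and Kur~\cite{HK}.
\item Under the three power constraints, the minimum error probability is asymptotic to that of random spherical coding throughout the interior of Burnashev's interval of tight exponents, including the critical rate (Theorem~\ref{thm:rate}). Above the critical rate it is asymptotic to $\Gamma(1-\rho)$ times the cone-packing bound, where $-\rho$ is the slope of the reliability function.
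\item For a fixed error probability, we obtain the logarithm of the largest codebook size up to $o(1)$ under the three constraints (Theorem~\ref{thm:size}).
\end{enumerate}

Section~\ref{sec:model} sets up the model and recalls Shannon's bounds. Section~\ref{sec:caps} proves the inequality for caps. Sections~\ref{sec:rate} and~\ref{sec:size} treat a fixed rate and a fixed error probability, respectively. Section~\ref{sec:num} evaluates the constants in two examples, and Section~\ref{sec:disc} describes what remains open.

\section{System Model and Preliminaries}\label{sec:model}
We normalize the noise variance to one, so that the channel density is $w(y|x)=(2\pi)^{-n/2}e^{-\|y-x\|^2/2}$ for $x,y\in\RR^n$. A codebook $\Cc=(x_1,\dots,x_M)$ is used with equiprobable messages and maximum likelihood (ML) decoding, with ties broken uniformly at random. Its average error probability is $\Pe(\Cc)$.

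Logarithms are natural. The standard normal density, distribution function and tail are $\varphi$, $\Phi$ and $Q$. We write $f\sim g$ if $f/g\to1$ as $n\to\infty$, and $f\asymp g$ if $f/g$ is bounded above and away from zero. Throughout, $\Ec$ is an independent exponential random variable of mean one, and $\gE=-\Ex\log\Ec$ is Euler's constant.

\subsection{Power constrained codebooks}
Fix the signal-to-noise ratio (SNR) $\Upsilon>0$, and let $C=\frac12\log(1+\Upsilon)$. The equal, maximal and average power constraints are, respectively,
\[
\|x_i\|^2=n\Upsilon\ \ \forall i,\qquad \|x_i\|^2\le n\Upsilon\ \ \forall i,\qquad \frac1M\sum_i\|x_i\|^2\le n\Upsilon .
\]
As in~\cite{VV}, the corresponding minimum error probabilities are $\epsilon^\star_{\mathrm e}\ge\epsilon^\star_{\mathrm m}\ge\epsilon^\star_{\mathrm a}$, which are functions of $(n,M,\Upsilon)$. For $i\in\{\mathrm e,\mathrm m,\mathrm a\}$, let $M_i^\star(n,\epsilon,\Upsilon)$ be the largest $M$ with $\epsilon_i^\star\le\epsilon$.

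\subsection{Level sets of the likelihood}
Write $w_i(y)=w(y|x_i)$ and $N(y,\ell)=|\{i:w_i(y)>\ell\}|$. Slicing the ML integral by levels (cf.~\cite{Bur,BKT}) gives
\begin{equation}\label{eq:Delta}
\Delta(\Cc)\triangleq|\Cc|\Pe(\Cc)=\int\Bigl(\sum_iw_i-\max_iw_i\Bigr)dy=\iint_{\ell>0}(N(y,\ell)-1)_+\,d\ell\,dy .
\end{equation}
On each sphere $\|y\|=r$, the sets $\{w_i>\ell\}$ are caps. For subsets $B_i$ of the unit sphere $\Sp^{n-1}$, with uniform probability measure $\mu$, we define their \emph{mass} and their \emph{overlap} as
\[
\lambda=\sum_i\mu(B_i),\qquad D=\lambda-\mu\Bigl(\bigcup_iB_i\Bigr)=\int\Bigl(\sum_i1_{B_i}-1\Bigr)_+d\mu .
\]
Both $D$ and $\Delta$ are superadditive over disjoint subfamilies, and they cannot increase when members are deleted. Dilating a codebook cannot increase $\Delta$, since the receiver may rescale the output and add noise.

We shall also use the following averaging inequality. Let $K$ be a positive definite kernel that is invariant under simultaneous rotation of its arguments, and let $\bar K$ be its average over independent rotations of the two arguments. Then, for real weights $p_i$,
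\begin{equation}\label{eq:avg}
\sum_{i,j}p_ip_jK(x_i,x_j)\ge\sum_{i,j}p_ip_j\bar K(x_i,x_j).
\end{equation}
Indeed, the difference is the $K$-energy of the measure $\sum_ip_i\delta_{x_i}$ minus its rotational average.

\subsection{Cone-packing and random-coding bounds}
Let $\Omega(c)=\mu\{y:y_1>c\}$, and let $\Theta$ be the cosine of the angle between an input of energy $n\Upsilon$ and the output. Shannon's bounds~\cite{Shannon59} are
\[
\ecp\triangleq\Pr[M\Omega(\Theta)>1]\ \le\ \epsilon^\star_{\mathrm e}\ \le\ \erc\triangleq\Ex\bigl[1-(1-\Omega(\Theta))^{M-1}\bigr],
\]
where $\erc$ is the exact error probability of independent uniform codewords on the sphere. Define
\[
q_c(y)=(2\pi)^{-n/2}\exp\Bigl(-\tfrac12\|y\|^2+c\sqrt{n\Upsilon}\,\|y\|-\tfrac12n\Upsilon\Bigr),\qquad g(c)=\int q_c(y)\,dy .
\]
The law of $\Theta$ is $-g(c)\,d\Omega(c)$. Put $\psi(\lambda)=\lambda-1+e^{-\lambda}$. Integrating by parts and using $(1-\Omega)^M\le e^{-M\Omega}$, we obtain
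\begin{equation}\label{eq:eo}
\erc\le\eo\triangleq\frac1M\int_{-\infty}^1\psi(M\Omega(c))\,g'(c)\,dc=\Pr[M\Omega(\Theta)>\Ec].
\end{equation}

We record some standard consequences of Laplace's method (cf.~\cite{Shannon59}). Uniformly on compact subsets of $(0,1)$,
\begin{equation}\label{eq:Omega}
\Omega(c)=\bigl(1+O(1/n)\bigr)\frac{(1-c^2)^{(n-1)/2}}{c\sqrt{2\pi n}} .
\end{equation}
Under the normalized densities $q_c$ and $\partial_cq_c$, the ratio $\|y\|/\sqrt n$ concentrates at $\varrho(c)=\frac12\bigl(c\sqrt\Upsilon+\sqrt{c^2\Upsilon+4}\bigr)$. Uniformly on $[0,1]$, both $g$ and $g'/n$ are asymptotic to $e^{nG(c)}$ times a positive continuous function, where $G'=\sqrt\Upsilon\varrho$. The random variable $\imath=-\log\Omega(\Theta)$ has density $g(c)\Omega(c)$ at the point $-\log\Omega(c)$. The logarithmic derivative of this density is $\rho(c)+o(1)$, where
\begin{equation}\label{eq:rho}
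\rho(c)=\sqrt\Upsilon\varrho(c)\,\frac{1-c^2}{c}-1,\qquad \rho'(c)<0 .
\end{equation}
A rate $R$ corresponds to $c_R=\sqrt{1-e^{-2R}}$. We have $\rho(c_R)=0$ at capacity, and $\rho(c_R)=1$ at the critical rate
\[
\Rcr=-\tfrac12\log(1-\tau),\qquad\text{where $\tau\in(0,1)$ solves } 4\tau=\Upsilon(1-\tau^2).
\]
For independent uniform $X,X'$ of energy $n\Upsilon$, the ensemble average of the union bound satisfies
\begin{equation}\label{eq:eu}
\eo\le M\,\Ex\Omega(\Theta)=M\,\Ex Q\Bigl(\frac{\|X-X'\|}2\Bigr)\sim\eu\triangleq\frac{Me^{-nR_0}}{2\sqrt{\pi n\tau(1-\tau)(1+\tau^2)}} .
\end{equation}
Here $R_0=\frac{\tau}{1+\tau}-\frac12\log(1-\tau^2)$, and the dominant cosine between $X$ and $X'$ is $\tau$. The error exponent at the critical rate is $\Ecr=R_0-\Rcr=\frac\tau{1+\tau}-\frac12\log(1+\tau)$.

\section{Lower Bounds for the Overlap of Spherical Caps}\label{sec:caps}
The cone-packing bound rests on the inequality $D\ge(\lambda-1)_+$, which allows the caps to tile the sphere. Independent small caps have expected overlap close to $\psi(\lambda)$. The next theorem shows that no arrangement does asymptotically better.

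\begin{theorem}[Overlap of caps]\label{thm:caps}
For each $n$, consider a finite family of caps $B_i=\{y\in\Sp^{n-1}:\ip{u_i}{y}>\cos\theta_i\}$ with $\|u_i\|=1$. Suppose that $\cot\theta_i=(1+O(n^{-1/2}))\nu$ uniformly in $i$, where $\nu=\nu_n>0$ and $n\nu^2\to\infty$. If the mass satisfies $\log(1/\lambda)\le\min\{n^{3/5},n\nu^2/3\}$, then
\[
D\ge(1-o(1))\,\psi(\lambda).
\]
\end{theorem}
\begin{IEEEproof}
See Section~\ref{sec:capsproof}.
\end{IEEEproof}

For $N$ caps of measure $1/N$ with $n,N\to\infty$ the hypotheses hold, so the covered fraction is at most $1-1/e+o(1)$. Random caps attain this value. Lower bounds on the overlap of Euclidean balls go back to Erd\H os, Few and Rogers~\cite{EFR}. Hoehner and Kur~\cite{HK} proved the sharp result for antipodal families with $N=e^{o(\sqrt n)}$. The exact optimum for $N\le n+1$ is found in~\cite{JLTW}.

\subsection{A one-sided Gaussian inequality}
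The shifted thresholds and exponential tilts in the next lemma come from Mulgund's proof of the weak simplex conjecture~\cite{Mul}, which builds on centered correlation inequalities such as~\cite{NT}. The lemma can be extracted from that argument. We give a short direct proof.

\begin{lemma}\label{lem:gauss}
Let $Z$ be standard Gaussian in $\RR^m$. For finitely many unit vectors $u_i$ and real numbers $s_i$,
\[
\Pr\Bigl[\ip{u_i}{Z}\le s_i+\frac{\varphi(s_i)}{\Phi(s_i)}\ \text{ for all }i\Bigr]\ge\prod_i\Phi(s_i).
\]
\end{lemma}
\begin{IEEEproof}
For a convex neighborhood $A$ of the origin, let $\mathcal G(A)=\inf_v\Ex[e^{\ip vZ};Z\in A]$. Then $\mathcal G(A)\le\Pr[Z\in A]$ and $\mathcal G(\RR^m)=1$. Put $b=s+\varphi(s)/\Phi(s)$, which is positive. By induction and rotation, it suffices to show that $\mathcal G(A\cap\{z_1\le b\})\ge\Phi(s)\mathcal G(A)$.

Fix $v$. For $t\ge0$, let $P_t$ be the probability measure whose density relative to the standard Gaussian is proportional to $1_A(z)e^{\ip vz-tz_1}$. Its normalizing constant is at least $\mathcal G(A)$, so
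\[
\Ex[e^{\ip vZ};Z\in A,\ Z_1\le b]\ge\mathcal G(A)\,\Ex_{P_t}[e^{tz_1};z_1\le b].
\]
If $P_0[z_1\le b]\ge\Phi(s)$, take $t=0$. Otherwise choose $t>0$ with $P_t[z_1\le b]=\Phi(s)$, which is possible because this probability tends to one as $t\to\infty$. By Pr\'ekopa's theorem, the law of $z_1$ under $P_t$ has a log-concave density relative to the standard normal law. It is therefore the image of that law under an increasing $1$-Lipschitz map~\cite{Caf}. This map sends $s$ to $b$, so its value at $y\le s$ is at least $b+y-s$. Hence $\Ex_{P_t}[z_1\,|\,z_1\le b]\ge b-s-\varphi(s)/\Phi(s)=0$. Jensen's inequality gives $\Ex_{P_t}[e^{tz_1};z_1\le b]\ge\Phi(s)$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:caps}}\label{sec:capsproof}
Passing to subsequences, we may assume that either (a) $\lambda$ is bounded away from zero, or (b) $\lambda\to0$. In case (a) let $T=\min\{\log n,\sqrt n\,\nu/2\}$. In case (b) define $T$ by $\lambda=e^{-0.475T^2}$. Put $m=n-1$. In both cases $T\to\infty$, $T^2\le3n^{3/5}$, and $a\triangleq T/\sqrt{m-T^2}<\nu$ for large $n$.

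\subsubsection{Reduction to large caps}
We restrict the caps to a random subsphere, in the spirit of the Elias argument. Choose $\alpha\in(0,\pi/2)$ with $\sin\alpha=a/\nu$. Let $Y_0$ be uniform on $\Sp^{n-1}$, let $V$ be a uniform unit vector orthogonal to $Y_0$, and set $Y=Y_0\cos\alpha+V\sin\alpha$. The pair $(Y_0,Y)$ is exchangeable. Given $Y_0$, the event $Y\in B_i$ says that $V$ lies in a cap of $\Sp^{m-1}$ with cosine
\[
\frac{t_i}{\sqrt m}=\frac{\cos\theta_i-b_i\cos\alpha}{\sin\alpha\sqrt{1-b_i^2}},\qquad b_i=\ip{u_i}{Y_0}.
\]

Now condition on $Y\in B_i$ instead, and write $O_P$ for bounds in probability that are uniform in $i$. By log-concavity, $\ip{u_i}Y-\cos\theta_i$ is stochastically smaller than an exponential variable of mean $\sin^2\theta_i/((n-3)\cos\theta_i)$. Since $\sqrt n\,a\to\infty$, this mean is $o(\sin\theta_i\sin\alpha/\sqrt n)$. Exchangeability then gives $b_i=\cos\theta_i\cos\alpha+O_P(\sin\theta_i\sin\alpha/\sqrt n)$. Consequently,
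\[
\cos\theta_i-b_i\cos\alpha=\sin\theta_i\sin\alpha\,\bigl(a+O_P(n^{-1/2})\bigr),\qquad
1-b_i^2=\sin^2\theta_i\,\bigl(1+a^2+O_P(n^{-1/2})\bigr),
\]
and therefore $t_i=T+O_P(1)$.

For each $Y_0$, keep only the caps with $|t_i-T|\le\log T$. Let $\lambda'$ and $D'$ be their mass and overlap on $\Sp^{m-1}$. We have shown that
\begin{equation}\label{eq:local}
\Ex\lambda'=(1-o(1))\lambda,\qquad D\ge\Ex D' .
\end{equation}
Below, $u_i$ and $p_i$ denote the centers and measures of the retained caps. All estimates are uniform in $Y_0$.

\subsubsection{Case (a)}
Let $t_i'=(1-m^{-1/4})t_i$, and define $s_i$ by $s_i+\varphi(s_i)/\Phi(s_i)=t_i'$. Since $T\to\infty$ and $T\le\log n$, we have $-\log\Phi(s_i)\sim Q(t_i')\sim Q(t_i)\sim p_i$. If $\ip{u_i}Z\le t_i'$ for all $i$ and $\|Z\|\ge(1-m^{-1/4})\sqrt m$, then $Z/\|Z\|$ is uncovered. By Lemma~\ref{lem:gauss}, the uncovered measure is thus at least $e^{-(1+o(1))\lambda'}-o(1)=e^{-\lambda'}-o(1)$. Hence $D'\ge\psi(\lambda')-o(1)$. The claim follows from \eqref{eq:local} and the convexity of $\psi$.

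\subsubsection{Case (b)}
Here $p_i=e^{-(1/2+o(1))T^2}$. We first show that a subfamily of mass $\Lambda\le5\lambda$ has overlap at least
\begin{equation}\label{eq:group}
\Lambda^2/2-o(\lambda^2).
\end{equation}

Let $J_{ij}$ be the measure of the intersection of caps $i$ and $j$. Put $r=\ip{u_i}{u_j}$ and $x=rT^2$. The joint density of $(\xi,\xi')=\sqrt m(\ip{u_i}V,\ip{u_j}V)$ is
\[
\frac{m-2}{2\pi m\sqrt{1-r^2}}\Bigl(1-\frac qm\Bigr)^{(m-4)/2},\qquad q=\xi^2+\xi'^2-2r\xi\xi'+r^2q .
\]
Suppose that $|r|\le0.1$ and $\xi,\xi'=T+O(\log T)$. Then $q\le2.4T^2$, and the logarithm of the last factor is $-q/2-q^2/(4m)+o(1)$. The marginal densities are $(1+o(1))\varphi(\xi)e^{-\xi^4/(4m)}$. The range $t_i<\xi<t_i+1$ carries measure $(1-o(1))p_i$. Comparing the densities on these ranges, and using $T^2/m=O(T^{-4/3})$, we obtain
\begin{equation}\label{eq:pair}
\log\frac{J_{ij}}{p_ip_j}\ge x-\frac{1.2x^2}{T^2}-O\Bigl(\frac{|x|\log T}T\Bigr)-\frac{T^4}{2m}-o(1),\qquad |r|\le0.1 .
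\end{equation}
The intersection of two caps grows as their centers approach each other. Hence, if some pair has $r\ge0.1$, then $J_{ij}\ge e^{-0.92T^2}\gg\lambda^2$, and \eqref{eq:group} holds. Assume from now on that $r<0.1$ for all pairs.

Let $k\sim T^{0.8}$ be odd, and let $P_k(x)=\sum_{l\le k}x^l/l!$. We have $P_k(x)\le e^x$ everywhere, $P_k(x)\le0$ for $x\le-k$, and $P_k(x)\le2^ke^{x/2}\le e^{0.8x}$ for $x\ge T^{0.9}$. Applying \eqref{eq:pair} separately for $|x|\le T^{0.9}$ and for $x>T^{0.9}$, we get
\[
J_{ij}\ge(1-o(1))\,e^{-T^4/(2m)}p_ip_jP_k(T^2\ip{u_i}{u_j})\qquad(i\ne j),
\]
with a common factor $1-o(1)$. The kernel $P_k(T^2\ip u{u'})$ is positive definite. Its average over the sphere is
\[
\sum_{l\le k/2}\frac{(T^4/2)^l}{l!\,m(m+2)\cdots(m+2l-2)}\sim e^{T^4/(2m)},
\]
because $T^4/m=o(k)$ and $k^2=o(m)$. The diagonal terms total at most $eT^{2k}\Lambda\max_ip_i=o(\lambda^2)$. Thus \eqref{eq:avg} gives $\sum_{i<j}J_{ij}\ge\Lambda^2/2-o(\lambda^2)$.

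Any three centers satisfy $\|u_i+u_j+u_l\|^2\le3.6$. A cap of cosine $c \geq 0$ in $\Sp^{m-1}$ has measure at most $e^{-mc^2/2}$, so every triple intersection has measure at most $e^{-(1.25-o(1))T^2}$. The subfamily has at most $e^{(0.025+o(1))T^2}$ members, so the triple intersections total $o(\lambda^2)$. The inequality $(N-1)_+\ge\binom N2-\binom N3$ now proves \eqref{eq:group}.

If $\lambda'\le5\lambda$, then \eqref{eq:group} gives $D'\ge\lambda\lambda'-\lambda^2/2-o(\lambda^2)$. If $\lambda'>5\lambda$, split the caps into groups with masses in $[2\lambda,5\lambda]$. Superadditivity and \eqref{eq:group} then give $D'\ge(1-o(1))\lambda\lambda'$. Taking expectations and using \eqref{eq:local}, we conclude that $D\ge(1-o(1))\lambda^2/2\sim\psi(\lambda)$. \hfill\IEEEQED

\section{Error Probability at a Fixed Rate}\label{sec:rate}
For $0\le s<1$, the Kabatiansky--Levenshtein function~\cite{KL} is
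\[
\RKL(s)=(1+a)\log(1+a)-a\log a,\qquad a=\tfrac12\bigl((1-s^2)^{-1/2}-1\bigr).
\]
Define
\begin{equation}\label{eq:Rbar}
\bar R\triangleq\Rcr+\min_{0\le s\le\tau}\Bigl\{\RKL(s)+\tfrac12\log(1-s)\Bigr\}.
\end{equation}
Since $\RKL(s)=o(s)$ as $s\to0$, we have $\bar R<\Rcr$ for every SNR. The rate $\bar R$ is the left endpoint of the interval in~\cite[Ths.~1 and~2]{Bur}. Our proof does not use those theorems.

\begin{theorem}[Minimum error probability]\label{thm:rate}
Fix $\Upsilon>0$ and $\bar R<R<C$, and let $M=\lceil e^{nR}\rceil$. Then
\begin{equation}\label{eq:main}
\epsilon^\star_{\mathrm e}\sim\epsilon^\star_{\mathrm m}\sim\epsilon^\star_{\mathrm a}\sim\erc\sim
\begin{cases}
\Gamma(1-\rho(c_R))\,\ecp,&\Rcr<R<C,\\
\eu/2,&R=\Rcr,\\
\eu,&\bar R<R<\Rcr .
\end{cases}
\end{equation}
\end{theorem}
\begin{IEEEproof}
By \eqref{eq:eo}, it suffices to prove that $\epsilon^\star_{\mathrm a}\ge(1-o(1))\eo$ and to evaluate $\eo$. This is done in the next three subsections.
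\end{IEEEproof}

The bounds in~\cite[Ths.~3 and~4]{VV} are at most $\ecp$. Theorem~\ref{thm:rate} therefore improves them asymptotically by at least the factor $\Gamma(1-\rho(c_R))>1$ for $R>\Rcr$, and by an unbounded factor for $\bar R<R\le\Rcr$.

\subsection{Removing the variation of the energies}
Write $\delta_i=\|x_i\|^2-n\Upsilon$. We call a sequence of codebooks \emph{admissible} if they have at most $M$ codewords, $|\delta_i|\le2\log^2n$ for all $i$, and
\begin{equation}\label{eq:adm}
\sum_ie^{-\kappa\delta_i}\ge(1-o(1))M\quad\text{uniformly for $\kappa$ in compact subsets of $(0,\infty)$.}
\end{equation}

\begin{lemma}\label{lem:adm}
Let $R<C$. If $\Cc$ has $M$ codewords, satisfies the average power constraint and has $\Pe(\Cc)\le\eo$, then there is an admissible $\Cc'$ with $\Delta(\Cc')\le\Delta(\Cc)$.
\end{lemma}
\begin{IEEEproof}
Suppose first that at most $M/n^2$ codewords have $\delta_i<-\log^2n$. Delete all codewords with $|\delta_i|>\log^2n$. We use $e^{-\kappa\delta}\ge1-\kappa\delta$, the constraint $\sum_i\delta_i\le0$, and the fact that $1-\kappa\delta_i<0$ when $\delta_i>\log^2n$. These show that the sum in \eqref{eq:adm} over the remaining codewords is at least $M-Mn^{-2}(1+\kappa n\Upsilon)$.

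Suppose next that more than $M/n^2$ codewords have $\delta_i<-\log^2n$. Two codewords in the unit ball have $\Delta\ge2Q(1)$. Since $\eo$ is exponentially small, superadditivity shows that only an exponentially small fraction of $\Cc$ lies in that ball. Divide the energies between $1$ and $n\Upsilon$ into $O(n^2\log n)$ intervals of ratio $1+n^{-2}$. One interval contains at least $Mn^{-5}$ of the low-energy codewords. Keep only these, and dilate them until the largest energy is $n\Upsilon-\log^2n$. The sum in \eqref{eq:adm} is then at least $Mn^{-5}e^{\kappa\log^2n}\ge M$.
\end{IEEEproof}

It remains to prove that $\Delta\ge(1-o(1))M\eo$ for admissible codebooks.

\subsection{Rates $\Rcr\le R<C$}
Substitute $\ell=q_c(y)$ in \eqref{eq:Delta}. This gives
\begin{equation}\label{eq:Dc}
\Delta=\int dc\int\partial_cq_c(y)\,D(\|y\|,c)\,dy,
\end{equation}
where $D(r,c)$ is the overlap of the caps with centers $x_i/\|x_i\|$ and cosines
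\begin{equation}\label{eq:ci}
c_i=\frac{cr\sqrt{n\Upsilon}+\delta_i/2}{r\|x_i\|}.
\end{equation}

Since $\psi(\lambda)\asymp\min\{\lambda,\lambda^2\}$, the exponent of the integrand in \eqref{eq:eo} has derivative $\frac c{1-c^2}\rho(c)$ for $0<c<c_R$, and derivative $\frac c{1-c^2}(\rho(c)-1)$ for $c>c_R$. The range $c\le0$ contributes at most $g(0)$ to $\eo$, which is negligible. We have $0<\rho(c_R)\le1$ and $\rho'<0$. Hence the range $|c-c_R|\le n^{-0.45}$ carries a fraction $1-o(1)$ of $\eo$. In this range, $M\Omega(c)\ge e^{-O(n^{0.55})}$.

Take such a $c$ and a typical radius $r=\sqrt n(\varrho(c)+o(1))$. By \eqref{eq:ci} and \eqref{eq:Omega}, we have $c_i=c+O(n^{-1}\log^2n)$ and
\[
\Omega(c_i)\sim\Omega(c)e^{-\kappa\delta_i},\qquad \kappa=\frac{c}{2\Upsilon(1-c^2)}\Bigl(\frac{\sqrt{n\Upsilon}}r-c\Bigr).
\]
The coefficient $\kappa$ has a positive limit, because $c_R\varrho(c_R)<\sqrt\Upsilon$ for $R<C$. By \eqref{eq:adm}, the caps have mass at least $(1-o(1))M\Omega(c)$. As $\psi$ is increasing and $\psi(\lambda)/\lambda^2$ is decreasing, Theorem~\ref{thm:caps} yields $D(r,c)\ge(1-o(1))\psi(M\Omega(c))$. Inserting this in \eqref{eq:Dc} proves that $\Delta\ge(1-o(1))M\eo$.

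We now evaluate $\eo$. For $R>\Rcr$, the logarithmic derivative \eqref{eq:rho} gives $\Pr[M\Omega(\Theta)>\lambda]\sim\lambda^{-\rho(c_R)}\ecp$ for each fixed $\lambda>0$. Since $\rho(c_R)<1$ and $\rho$ decreases, dominated convergence gives $\eo/\ecp\to\Ex\,\Ec^{-\rho(c_R)}=\Gamma(1-\rho(c_R))$.

For $R=\Rcr$, the law of $\Theta$ weighted by $\Omega(\Theta)$ is asymptotically normal around $c_R$ on the scale $n^{-1/2}$. On this scale, $(1-e^{-M\Omega})/(M\Omega)$ tends to zero on the left of $c_R$ and to one on the right. Hence $\eo\sim\eu/2$.

\subsection{Rates $\bar R<R<\Rcr$}
Let $U_i=\sum_{j\ne i}Q(\|x_i-x_j\|/2)$ and $U=\sum_iU_i$. The union bound states that $\Delta\le U$. We use two further results. The first has no restriction on the codebook size.

\begin{proposition}[Tightness of the union bound]\label{prop:union}
Fix $E>\Ecr$, and consider a sequence of codebooks with $\max_i\|x_i\|^2\le n\Upsilon+o(n)$.
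\begin{enumerate}
\item If every codeword has conditional error probability at most $e^{-nE}$, then $U=O(\Delta)$.
\item If $\max_iU_i\le e^{-nE}$, then $\Delta\sim U$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:union}.
\end{IEEEproof}

\begin{proposition}[Minimum of the union bound]\label{prop:energy}
If $R>\bar R$, then admissible codebooks satisfy $U\ge(1-o(1))M\eu$.
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:energy}.
\end{IEEEproof}

Take an admissible codebook with $\Delta\le M\eo$, and choose $E$ with $\Ecr<E<R_0-R$. Delete the codewords whose conditional error probability exceeds $e^{-nE}$. By \eqref{eq:eu} and Markov's inequality, their number is exponentially smaller than $M$. By part 1 of Proposition~\ref{prop:union}, the remaining codebook has $U=O(M\eu)$. Now delete the codewords with $U_i>e^{-nE}$, which are again exponentially few relative to $M$.

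The resulting codebook is still admissible, since each term in \eqref{eq:adm} is $e^{o(n)}$. Part 2 of Proposition~\ref{prop:union} and Proposition~\ref{prop:energy} give $\Delta\ge(1-o(1))M\eu$. Together with \eqref{eq:eu}, this completes the proof of Theorem~\ref{thm:rate}.

\section{Codebook Size at a Fixed Error Probability}\label{sec:size}
For a power $a>0$, let $V(a)=\frac{a(a+2)}{2(1+a)^2}$ and define
\begin{align*}
F(a,z)\triangleq{}&\frac n2\log(1+a)-\sqrt{nV(a)}\,z+\frac12\log n+\frac{6+6a+4a^2+a^3}{6(1+a)^2(2+a)}\,z^2\\
&+\log\frac{\sqrt{2\pi a}}{1+a}+\frac{a(9+5a)}{6(1+a)(2+a)} .
\end{align*}
The coefficient of $z^2$ is the channel skewness of~\cite{YKE}.

\begin{theorem}[Largest codebook size]\label{thm:size}
Fix $\Upsilon>0$ and $0<\epsilon<1$. Then
\begin{align}
\log M^\star_i&=F\bigl(\Upsilon,Q^{-1}(\epsilon)\bigr)-\gE+o(1),\qquad i\in\{\mathrm e,\mathrm m\},\label{eq:Mm}\\
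\log M^\star_{\mathrm a}&=\max_{0\le z\le4\sqrt{\log n}}F\Bigl(\frac{\Upsilon\,\Phi(z)}{1-\epsilon},z\Bigr)-\log(1-\epsilon)-\gE+o(1).\label{eq:Ma}
\end{align}
\end{theorem}
\begin{IEEEproof}
See Section~\ref{sec:sizeproof}.
\end{IEEEproof}

Formula \eqref{eq:Mm} is attained by random spherical codes. Formula \eqref{eq:Ma} is attained by adding copies of the zero codeword to a random spherical code, which is the construction of~\cite{PolThesis,YCDP}. The optimal input distribution in~\cite{VV} has the same shape.

\subsection{A refinement of the meta-converse}
Powers $a$ range over a fixed compact subset of $(0,\infty)$. Let $\zeta(a,s)$ be the solution $z$ of $F(a,z)=s$ with $|z|\le\log n$, and let $\imath_a$ be the variable $\imath$ for power $a$. We have $\partial_s\zeta\sim-1/\sqrt{nV(a)}$, $\partial_a\zeta\asymp\sqrt n$ and $\partial_a^2\zeta=O(\sqrt n)$.

\begin{lemma}\label{lem:quantile}
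Let $\xi$ be independent of $\imath_a$, with $\Ex e^{|\xi|/2}=O(1)$. Uniformly for $|\zeta(a,s)|\le5\sqrt{\log n}$,
\[
\Pr[\imath_a<s+\xi]=Q\bigl(\zeta(a,s+\Ex\xi+o(1))\bigr).
\]
In the same range, the density of $\imath_a$ at $s$ is asymptotic to $\varphi(\zeta(a,s))/\sqrt{nV(a)}$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:quantile}.
\end{IEEEproof}

The next bound is a meta-converse in which the codebook size is perturbed by a random factor. Fix $K\ge1$ and let $\Lambda=\min\{\Ec,K\}+e^{-K}$. Then $\Ex\Lambda=1$, and $\Ex\log\Lambda\to-\gE$ as $K\to\infty$.

\begin{lemma}\label{lem:meta}
Let $M_0\asymp M$ and $s_0=\log M_0+1-\Ex\log\Lambda$. Let $\mathcal I$ be the interval of powers with $|\zeta(a,s_0)|\le3\sqrt{\log n}$, and choose $a_0\in\mathcal I$. There is a non-increasing function $h$ such that every codebook of size $M$ satisfies
\begin{equation}\label{eq:meta}
\Pe(\Cc)\ge\frac1M\sum_ih\Bigl(\frac{\|x_i\|^2}n\Bigr)-\frac{M_0}M\beta-o(1/n),\qquad \beta\sim\frac{\varphi(\zeta(a_0,s_0))}{\sqrt{nV(a_0)}} .
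\end{equation}
Moreover, uniformly for $a=a_0+u/\sqrt n\in\mathcal I$,
\begin{equation}\label{eq:h}
h(a)\ge Q\bigl(\zeta(a,\,s_0-o(1)-O(|u|\log n))\bigr)-o(1/n).
\end{equation}
\end{lemma}
\begin{IEEEproof}
In this proof $q_c$ and $g$ refer to the power $a_0$. Define $c(\Lambda)$ by $M_0\Omega(c(\Lambda))=\Lambda$. Then $c(\Lambda)=\sqrt{a_0/(1+a_0)}+O(\sqrt{n^{-1}\log n})$. Let $\bar q_\Lambda$ agree with $q_{c(\Lambda)}$ for $\|y\|\ge c(\Lambda)\sqrt{na_0}$, and extend it as a constant inside this ball. The function $\bar q_\Lambda$ is radially non-increasing.

Call a radius $r$ typical if $|r-\sqrt{n(1+a_0)}|\le\log n$. The radial distribution of $\bar q_\Lambda$ is log-concave and has width $O(1)$, and its mode is $\sqrt{n(1+a_0)}+O(\sqrt{\log n})$. Atypical radii therefore carry a fraction of its integral that is smaller than any power of $n$. Also $g(c(\Lambda))=O(M)$, since $g\Omega\le1$.

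Let $\lambda$ and $D$ be the mass and overlap of the caps $\{w_i>\ell\}$ on a sphere of typical radius $r$. We claim that, for large $n$,
\begin{equation}\label{eq:point}
D\ge\Ex\bigl[(\lambda-\Lambda)\,1\{\ell<\bar q_\Lambda(r)\}\bigr].
\end{equation}
If the indicator does not depend on $\Lambda$, this follows from $D\ge(\lambda-1)_+$.

Otherwise $\ell=q_c(r)$ for some $c$ with $M\Omega(c)\asymp1$. Put $p^2=2cr\sqrt{na_0}-na_0$, so that $p=\sqrt{na_0}+O(\log n)$. The cosine \eqref{eq:ci} of any codeword, whatever its energy, satisfies
\[
c_i=\frac{p^2+\|x_i\|^2}{2r\|x_i\|}\ge\frac pr=c-\frac{(p-\sqrt{na_0})^2}{2r\sqrt{na_0}}=c-O\Bigl(\frac{\log^2n}n\Bigr).
\]
A codeword at the origin has an empty cap. The caps with $c_i>c+n^{-1/2}$ have total mass $o(1)$. Theorem~\ref{thm:caps}, applied to the others, gives $D\ge\psi(\lambda)-o(1)$ for $e^{-K}\le\lambda\le K+e^{-K}$. In this range,
\[
\Ex(\lambda-\Lambda)_+=\psi(\lambda-e^{-K})\le\psi(\lambda)-\psi(e^{-K}).
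\]
Outside this range, $\Ex(\lambda-\Lambda)_+=(\lambda-1)_+$. Thus $D\ge\Ex(\lambda-\Lambda)_+$ in all cases, which proves \eqref{eq:point}.

At an atypical radius, \eqref{eq:point} fails by at most one, and only when $\ell<\max_\Lambda\bar q_\Lambda(r)$. Integrating over $y$ and $\ell$ in \eqref{eq:Delta} now gives \eqref{eq:meta}, with
\[
h(\|x\|^2/n)=\Ex\int\min\{w(y|x),\bar q_\Lambda(y)\}\,dy,\qquad \beta=\Ex\bigl[(g\Omega)(c(\Lambda))\bigr].
\]
The estimate for $\beta$ follows from Lemma~\ref{lem:quantile}. Slicing by levels expresses $h$ as an integral of volumes of intersections of two balls with centers $0$ and $x$. Hence $h$ is non-increasing.

Finally let $\|x\|^2=na$ with $a\in\mathcal I$, and let $q^{a}_c$ and $g^a$ refer to the power $a$. At typical radii,
\[
\log\frac{q_c}{q^a_c}=\bigl(\sqrt{na_0}-\sqrt{na}\bigr)\Bigl(cr-\frac{\sqrt{na_0}+\sqrt{na}}2\Bigr)=O(|u|\log n).
\]
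So $\bar q_\Lambda\ge q^a_{c'}$ at these radii, with $c'=c(\Lambda)-O(|u|n^{-1}\log n)$. Under $w(\cdot|x)$, atypical radii have probability $o(1/n)$. With $s'=-\log\Omega(c')$, Lemma~\ref{lem:quantile} gives
\[
\int\min\{w(y|x),q^a_{c'}(y)\}\,dy=\Pr[\imath_a<s']+g^a(c')\Omega(c')=Q\bigl(\zeta(a,s'+1+o(1))\bigr).
\]
Since $s'=\log M_0-\log\Lambda-O(|u|\log n)$, averaging over $\Lambda$ yields \eqref{eq:h}.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:size}}\label{sec:sizeproof}
We use the known estimates $\log M^\star_{\mathrm m}=nC+O(\sqrt n)$~\cite{PPV} and $\log M^\star_{\mathrm a}=\frac n2\log\bigl(1+\frac\Upsilon{1-\epsilon}\bigr)+o(n)$~\cite[Th.~77]{PolThesis}.

\subsubsection{Achievability}
Lemma~\ref{lem:quantile} with $\xi=-\log\Ec$ shows that $\eo=Q(\zeta(\Upsilon,\log M+\gE+o(1)))$. By \eqref{eq:eo}, this proves the lower bound in \eqref{eq:Mm}.

Let $z$ attain the maximum in \eqref{eq:Ma}. Differentiation shows that $\varphi(z)\asymp n^{-1/2}$. Put $a=\Upsilon\Phi(z)/(1-\epsilon)$ and fix $\eta>0$. There is a code of equal power $a$ with $m=\lfloor e^{F(a,z)-\gE-\eta}\rfloor$ codewords whose probability of correct decoding exceeds $\Phi(z)$ by a quantity of order $1/n$. Add zero codewords until the size is $\lceil m\Phi(z)/(1-\epsilon)\rceil$. The average power is then at most $\Upsilon$, and the error probability is at most $\epsilon$. Letting $\eta\to0$ proves the lower bound in \eqref{eq:Ma}.

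\subsubsection{Converse, maximal power constraint}
Apply Lemma~\ref{lem:meta} with $M_0=M=M^\star_{\mathrm m}$ and $a_0=\Upsilon$. Since $h$ is non-increasing,
\[
\epsilon\ge h(\Upsilon)-\beta-o(1/n)\ge Q\bigl(\zeta(\Upsilon,s_0-1-o(1))\bigr).
\]
Thus $\log M\le F(\Upsilon,Q^{-1}(\epsilon))+\Ex\log\Lambda+o(1)$. Letting $K\to\infty$ proves \eqref{eq:Mm}.

\subsubsection{Converse, average power constraint}
Take $M=M^\star_{\mathrm a}$ and $M_0=(1-\epsilon)M$. Put $s=s_0-1/K$ and $f(a)=Q(\zeta(a,s))$. Choose $a_0$ to maximize $(1-f(a))/a$ over $\mathcal I$. Differentiation shows that $a_0$ is an interior point and that $\varphi(\zeta(a_0,s))\asymp n^{-1/2}$. In particular, $\beta\asymp1/n$. Also $a_0\to\Upsilon/(1-\epsilon)$. The line
\[
L(a)=1-\frac a{a_0}\bigl(1-f(a_0)\bigr)
\]
is tangent to $f$ at $a_0$, and $|L|=O(\sqrt{n^{-1}\log n})$ on $\mathcal I$. We show that $h\ge L-o(1/n)$ on $[0,\infty)$.

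As a function of $u=\sqrt n(a-a_0)$, $f$ is convex where $\zeta\ge1$. Its second derivative is at least a constant times $n^{-1/2}$ for $|u|\le1/\log n$. Where $\zeta\le1$, we have $f\ge Q(1)$. Hence, for a constant $c_1>0$,
\[
f-L\ge c_1n^{-1/2}\min\{u^2,\log^{-2}n\}\quad\text{on }\mathcal I .
\]
By \eqref{eq:h}, $h\ge\bigl(1-O(|u|n^{-1/2}\log^2n)\bigr)f-o(1/n)$ on $\mathcal I$. Therefore
\[
h-L\ge\tfrac12(f-L)-O(|u|n^{-1}\log^3n)-o(1/n).
\]
The middle term is $o(1/n)$ if $|u|\le n^{-1/4}$, and it is dominated by the first term otherwise. To the right of $\mathcal I$ we have $L<0$. To the left of $\mathcal I$, monotonicity and \eqref{eq:h} give $h\ge1-o(1/n)$. This proves that $h\ge L-o(1/n)$.

The function $L$ is affine and decreasing, so \eqref{eq:meta} and the power constraint give $\epsilon\ge L(\Upsilon)-(1-\epsilon)\beta-o(1/n)$. Since $\Upsilon/a_0\to1-\epsilon$, it follows that
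\[
1-\epsilon\le\frac\Upsilon{a_0}\bigl(1-f(a_0)+(1+o(1))\beta\bigr)=\frac\Upsilon{a_0}\Phi(z),\qquad z=\zeta(a_0,s-1+o(1)).
\]
As $F$ increases with the power, $s-1+o(1)=F(a_0,z)\le F(\Upsilon\Phi(z)/(1-\epsilon),z)$. We substitute the value of $s$ and let $K\to\infty$ to obtain \eqref{eq:Ma}. \hfill\IEEEQED

\section{Numerical Examples}\label{sec:num}
Rates in this section are in bits per channel use. At an SNR of $0$~dB, we have $\bar R\approx0.110$, $\Rcr\approx0.194$ and $C=0.5$. At $10$~dB, we have $\bar R\approx1.137$, $\Rcr\approx1.236$ and $C\approx1.730$.

One of the examples in~\cite{VV} uses $10$~dB and $R=1.5$. There $\rho(c_R)\approx0.379$, so the minimum error probability is asymptotically about $1.44$ times the cone-packing bound under each of the three constraints.

For a fixed error probability, Lemma~\ref{lem:quantile} shows that the cone-packing bound allows $\exp\{F(\Upsilon,Q^{-1}(\epsilon))+o(1)\}$ codewords. By \eqref{eq:Mm}, the best equal-power or maximal-power code has a fraction $e^{-\gE}\approx0.561$ of this number. The fraction depends on neither $\Upsilon$ nor $\epsilon$.

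\section{Discussion}\label{sec:disc}
For $\bar R<R<C$, the constant factor between Shannon's bounds is entirely a loss of the converse. No choice of codewords improves on the random spherical ensemble by a fixed factor, even when the energies are allowed to vary. Two limitations should be noted.
\begin{itemize}
\item The results are asymptotic, and we have not made the $o(1)$ terms explicit. At a given short blocklength, the bounds of~\cite{Shannon59,VV} remain the ones to compute.
\item Theorem~\ref{thm:rate} does not extend below $R_{\mathrm x}=-\frac12\log(1-\tau^2)$, where expurgation improves the exponent~\cite{Shannon59}. We do not settle the range $R_{\mathrm x}\le R\le\bar R$.
\end{itemize}
Proposition~\ref{prop:union} holds at all rates below $\Rcr$, so the only missing step for $R_{\mathrm x}<R\le\bar R$ is Proposition~\ref{prop:energy}, which is an energy minimization problem. Recent progress on linear programming bounds for spherical codes (see~\cite{Sal} and its references) may lower the threshold $\bar R$. We have not proved the corresponding energy bound.

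\appendices
\section{Proof of Proposition~\ref{prop:union}}\label{app:union}
Write $d_{ij}=\|x_i-x_j\|$, so that $\int\min\{w_i,w_j\}\,dy=2Q(d_{ij}/2)$. Let $\pi$ be the probability distribution of $(I,J,Y,\ell)$ with density
\[
\frac1{2U}\,1\{i\ne j,\ 0<\ell<\min\{w_i(y),w_j(y)\}\}.
\]
The density of $(Y,\ell)$ is $N(N-1)/(2U)$. Given $(Y,\ell)$, the pair $(I,J)$ is uniform over the ordered pairs of distinct members of the list $\{i:w_i(Y)>\ell\}$. We first show that, under the hypothesis of part 1, there is a constant $N_0$ such that
\begin{equation}\label{eq:heavy}
\pi[N\ge N_0]\le1/n\quad\text{for all large }n .
\end{equation}
Part 1 then follows from $2U\pi[N<N_0]\le N_0\Delta$.

\subsection{Long lists are rare}
If \eqref{eq:heavy} fails, there is a subsequence along which $N_0\to\infty$ and $\pi[N\ge N_0]>1/n$. Let $P$ be $\pi$ conditioned on this event. All expectations in this subsection are under $P$. Put $X=x_I$, $X'=x_J$ and $Z=Y-(X+X')/2$. Define $u$ and $v$ by
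\[
\Ex\|X-X'\|^2=4nu,\qquad\Ex\|X+X'\|^2=4nv ,
\]
so that $u+v\le\Upsilon+o(1)$.

We have $\min\{w_i,w_j\}\le\sqrt{w_iw_j}$ and $e^{-d_{ij}^2/8}\le O(\sqrt n)\,Q(d_{ij}/2)$. Hence the law of $(I,J,Z)$ under $P$ is at most $O(n^{3/2})$ times the product of $\pi_{IJ}$ and the standard Gaussian law. The conditional relative entropy of $Z$ given $(I,J)$ from the standard Gaussian is therefore $O(\log n)$. Talagrand's inequality~\cite{Tal} bounds the squared Wasserstein distance by twice the relative entropy. It follows that the four quantities
\begin{equation}\label{eq:moments}
\Ex\|Z\|^2-n,\qquad\Ex\ip ZX,\qquad\Ex\ip Z{X'},\qquad h(Z|I,J)-\tfrac n2\log(2\pi e)
\end{equation}
are $O(\sqrt{n\log n})$. Here $h$ denotes differential entropy.

The list has at least $N_0\to\infty$ members, and $(I,J)$ is a uniform pair from it. So the minimum mean-square error satisfies
\begin{equation}\label{eq:mmse}
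\mmse(X'|Y,I)\ge\mmse(X'|Y,\ell,I)=\tfrac12\Ex\|X-X'\|^2-o(n)=2nu-o(n).
\end{equation}
The linear estimator $vY/(1+v)$ has mean-square error $n(u+v/(1+v))+o(n)$. Thus $u\le v/(1+v)+o(1)$. The equation $u=(\Upsilon-u)/(1+\Upsilon-u)$ has the root $2\tau/(1+\tau)$ in $(0,1)$, so
\begin{equation}\label{eq:ustar}
u\le\frac{2\tau}{1+\tau}+o(1).
\end{equation}

We next bound $h(Y|I)$ from below. Add the same independent Gaussian vector, of covariance $s$ times the identity with $s=n^{-1/4}$, to $Y$ and to $Z$. Call the results $Y_s$ and $Z_s$. By \eqref{eq:moments} and the Gaussian maximum entropy bound,
\begin{equation}\label{eq:hs}
h(Z_s|I,J)-h(Z|I,J)\le ns/2+O(\sqrt{n\log n}).
\end{equation}
Let $\mathcal J$ denote Fisher information. It is non-increasing along the heat flow, and it equals twice the derivative of the entropy (de Bruijn's identity). Hence $\mathcal J(Z_s|I,J)\le n+o(n)$.

The score $S$ of $Z_s$ given $(I,J)$ satisfies $\Ex\ip S{Z_s}=-n$, so $\Ex\|S+Z_s\|^2=o(n)$. The score of $Y_s$ given $I$ is $\Ex[S|Y_s,I]$. Using \eqref{eq:mmse}, we find
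\[
\mathcal J(Y_s|I)=\Ex\bigl\|\Ex[Z_s|Y_s,I]\bigr\|^2+o(n)=n-\tfrac14\mmse(X'|Y_s,I)+o(n)\le n(1-u/2)+o(n).
\]
Stam's inequality $h\ge\frac n2\log(2\pi en/\mathcal J)$~\cite{Stam} extends to conditional quantities by Jensen's inequality. By data processing, $h(Y|I)-h(Z|I,J)\ge h(Y_s|I)-h(Z_s|I,J)$. Combining these facts with \eqref{eq:hs} gives
\[
h(Y|I)\ge\frac n2\log\frac{2\pi e}{1-u/2}-o(n).
\]

Since $\Ex\|Y-X\|^2=n(1+u)+o(n)$, the conditional relative entropy between $P_{Y|I}$ and the true channel is at most
\[
\frac n2\Bigl(u+\log\bigl(1-\tfrac u2\bigr)\Bigr)+o(n)\le n\Ecr+o(n).
\]
The last step uses \eqref{eq:ustar} and the monotonicity of the left side on $[0,1]$. On the other hand, the ML decoder errs with probability at least $1-1/N_0$ under $P$, and with probability at most $e^{-nE}$ on the true channel. By data processing, the same relative entropy is at least $(1-1/N_0)nE-\log2$. This contradicts $E>\Ecr$ and proves \eqref{eq:heavy}.

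\subsection{Lists of length three or more are rare}
Assume now that $\max_iU_i\le e^{-nE}$, so that \eqref{eq:heavy} applies. Since $U\pi[N=2]\le\Delta\le U$, it suffices to show that $\pi[N\ge3]\to0$.

Call a pair $(i,j)$ obstructed if $d_{ik}^2+d_{jk}^2\le d_{ij}^2+4nE$ for some third index $k$. For such a pair, $Q(d_{ij}/2)\le O(n)e^{nE/2}Q(d_{ik}/2)Q(d_{jk}/2)$. The $\pi$-probability of an obstructed pair is therefore at most $O(n)e^{nE/2}\sum_kU_k^2/U=o(1)$.

Condition on an unobstructed pair. Write
\[
Y=\frac{x_i+x_j}2+\xi e+Z',\qquad e=\frac{x_i-x_j}{d_{ij}},\qquad Z'\perp e,\qquad \ell=e^{-\Ec}\min\{w_i(Y),w_j(Y)\}.
\]
The variables $\xi$, $Z'$ and $\Ec$ are independent. The vector $Z'$ is standard Gaussian in $e^\perp$, and $\xi$ has density proportional to $e^{-(|\xi|+d_{ij}/2)^2/2}$. Put $v_k=x_k-(x_i+x_j)/2$. Codeword $k$ is in the list exactly when
\[
\ip{Z'}{v_k}>\tfrac14(d_{ik}^2+d_{jk}^2-d_{ij}^2)-\xi\ip e{v_k}-\tfrac12|\xi|d_{ij}-\Ec .
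\]
With probability $1-o(1)$ we have $|\xi|,\Ec\le\log n$. Condition on such values. The inequalities above then define half-spaces for $Z'$, possibly empty, at distance at least $c_2\sqrt n$ from the origin. Here $c_2>0$ is a constant.

Fix $\eta>0$, and suppose that the union of these half-spaces has probability at least $\eta$. Each half-space has probability $o(1)$. We can therefore choose greedily $N_0$ disjoint groups of half-spaces whose unions have probabilities in $[\eta/(2N_0),\eta/N_0]$. By Gaussian concentration, there is a constant $A=A(\eta,N_0)$ such that, with probability at least $1/2$, $Z'$ lies within distance $A$ of each of these unions. In that event, $\bigl(1+2A/(c_2\sqrt n)\bigr)Z'$ belongs to at least $N_0$ half-spaces.

The likelihood ratio between this dilated vector and $Z'$ has a second moment bounded in $n$. By the Cauchy--Schwarz inequality, the conditional probability of $N\ge N_0$ is at least a constant $c_3=c_3(\eta,N_0)>0$. Thus
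\[
\pi[N\ge3]\le\eta+\pi[N\ge N_0]/c_3+o(1).
\]
Since $\eta$ is arbitrary, \eqref{eq:heavy} completes the proof. \hfill\IEEEQED

\section{Proof of Proposition~\ref{prop:energy}}\label{app:energy}
We use the Hermite interpolation method for energy bounds of Cohn and Kumar~\cite{CK} (see also~\cite{BDHSS}), together with a smooth version of the restriction to a cap in~\cite{KL}. A sharp asymptotic energy bound in Euclidean space was obtained by Cohn and de Courcy-Ireland~\cite{CdCI}.

\subsection{Interpolation on the sphere}
Let $t$ be the cosine between independent uniform points of $\Sp^{n-2}$. Let $p_0,p_1,\dots$ be its orthonormal polynomials, with positive leading coefficients. They define positive definite kernels on the sphere. For even $k$, let $t_1<\dots<t_k$ be the zeros of $p_k$, and put $L_k=\sum_{j<k}p_j(1)^2$. For each $s'\in(0,1)$, one can choose $k$ proportional to $n$, up to rounding, so that~\cite{KL}
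\begin{equation}\label{eq:KL}
t_k\to s',\qquad \tfrac1n\log L_k\to\RKL(s').
\end{equation}
Let $Hf$ be the polynomial of degree less than $2k$ that agrees with $f$ and $f'$ at these zeros.

\begin{lemma}\label{lem:hermite}
The interpolant of every monomial $t^j$ is positive definite on $\Sp^{n-2}$. For $f(t)=e^{\theta t}$ with $\theta>0$,
\[
Hf\le f,\qquad \Ex Hf(t)\ge\Ex[f(t);t\le t_k],\qquad Hf(1)\le\Bigl(1+2\theta+\frac n{1-t_k}\Bigr)L_k\,\Ex f(t).
\]
\end{lemma}
\begin{IEEEproof}
The polynomials $p_{2j}$ are orthogonal polynomials in the variable $y=t^2$. Let $y_1<\dots<y_{k/2}$ be the zeros of $p_k$ in this variable. By~\cite[Th.~3.1]{CK}, each partial product $\prod_{l\le i}(y-y_l)$ is a nonnegative combination of these orthogonal polynomials, and hence is positive definite. Interpolate $y^j$ at the nodes $y_1,y_1,y_2,y_2,\dots$. The divided differences are nonnegative, so Newton's formula expresses the interpolant as a nonnegative combination of products of partial products. This interpolant is $H(t^{2j})$, and multiplying it by $t$ gives $H(t^{2j+1})$. Products of positive definite kernels are positive definite, which proves the first assertion.

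The inequality $Hf\le f$ follows from the remainder formula. For the second inequality, let $p$ interpolate $f$ doubly at $t_1,\dots,t_{k-1}$ and simply at $t_k$. The remainder formula gives $p\ge f$ for $t\le t_k$, and Newton's formula gives $p\ge0$ for $t\ge t_k$. Gaussian quadrature, with weights $\omega_j$, gives $\Ex p=\sum_j\omega_jf(t_j)=\Ex Hf$.

For the last inequality, let $l_j$ be the Lagrange polynomials of the nodes. Hermite's formula reads
\[
Hf(1)=\sum_jf(t_j)\Bigl[1+\Bigl(\theta-\frac{p_k''(t_j)}{p_k'(t_j)}\Bigr)(1-t_j)\Bigr]l_j(1)^2 .
\]
The Gegenbauer equation gives $p_k''(t_j)/p_k'(t_j)=(n-2)t_j/(1-t_j^2)$. The Cauchy--Schwarz inequality gives $l_j(1)^2\le L_k\Ex l_j^2=L_k\omega_j$. Finally, $\sum_j\omega_jf(t_j)=\Ex Hf\le\Ex f$.
\end{IEEEproof}

\subsection{A positive definite minorant}
Let $Z_b=\Ex e^{-b\|X-X'\|^2}$ for independent uniform $X,X'$ of energy $n\Upsilon$. Craig's formula states that
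\[
Q(d/2)=\frac1\pi\int_0^{\pi/2}e^{-d^2/(8\sin^2\phi)}\,d\phi .
\]
The values $b=1/(8\sin^2\phi)>1/8+n^{-1/2}$ contribute a vanishing fraction of $\Ex Q(\|X-X'\|/2)$. By \eqref{eq:eu}, it is enough to prove that, for every sequence $b\to1/8$,
\begin{equation}\label{eq:goal}
\sum_{i\ne j}e^{-b\|x_i-x_j\|^2}\ge(1-o(1))M^2Z_b .
\end{equation}

For $v>1$ and $z\in\RR^n$, define
\[
K_z(x,x')=e^{-b\|x-x'\|^2}(2\pi v)^{-n/2}e^{-\|z-(x+x')/2\|^2/(2v)}=\chi_z(x)\chi_z(x')e^{\theta\ip x{x'}},
\]
where $\theta=2b-1/(4v)>0$ and $\chi_z$ is a positive function. Then $\int K_z\,dz=e^{-b\|x-x'\|^2}$.

Take independent uniform $X,X'$ with energies $n\Upsilon+O(\log^2n)$, and give $(X,X',z)$ the probability law weighted by $K_z(X,X')$. Put $m_0=\Upsilon(1+\tau)/2$. Under this law, the following limits hold in probability:
\[
\cos(X,X')\to\tau,\qquad\frac{\|z\|^2}n\to m_0+v,\qquad\cos(X,z),\ \cos(X',z)\to c\triangleq\frac{m_0}{\sqrt{\Upsilon(m_0+v)}} .
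\]
The cosine between the projections of $X$ and $X'$ on $z^\perp$ therefore tends to $s=(\tau-c^2)/(1-c^2)$. As $v$ ranges over $(1,\infty)$, both $c^2$ and $s$ range over $(0,\tau)$. Also $1-c^2=(1-\tau)/(1-s)$. Since $R>\bar R$, we can fix $v$ and $s'>s$ such that
\begin{equation}\label{eq:slack}
R>\RKL(s')-\tfrac12\log(1-c^2).
\end{equation}
Choose $k$ as in \eqref{eq:KL}, and fix a small $\eta>0$.

Call $(x,z)$ typical if $|\cos(x,z)-c|\le\eta$ and $|\|z\|^2/n-m_0-v|\le\eta$. Write $x=pz/\|z\|+ru$, where $r\ge0$ and $u\perp z$ is a unit vector, and do the same for $x'$. Then
\[
K_z(x,x')=\chi_z(x)\chi_z(x')e^{\theta pp'}f(\ip u{u'}),\qquad f(t)=e^{\theta rr't}.
\]
Define $\tilde K_z$ by replacing $f$ with $Hf$ when both $(x,z)$ and $(x',z)$ are typical, and set $\tilde K_z=0$ otherwise. We have $Hf=\sum_j(\theta rr')^jH(t^j)/j!$. By Lemma~\ref{lem:hermite}, the kernel $K=\int\tilde K_z\,dz$ is positive definite and satisfies $K(x,x')\le e^{-b\|x-x'\|^2}$. It is also rotation invariant. We estimate its average and its diagonal.

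Let $X,X'$ be independent and uniform with the energies of $x_i,x_j$. Given $z$ and their components along $z$, the directions $u,u'$ are independent and uniform. Apply the second inequality of Lemma~\ref{lem:hermite}. Under the weighted law, both pairs are typical and $\ip u{u'}\le t_k$ with probability $1-o(1)$. Hence
\[
\bar K(x_i,x_j)\ge(1-o(1))\,\Ex e^{-b\|X-X'\|^2}.
\]
With $t=\cos(X,X')$, we have $\|X-X'\|^2=(2n\Upsilon+\delta_i+\delta_j)(1-t)+o(1)$. Jensen's inequality under the law of $t$ weighted by $e^{-2bn\Upsilon(1-t)}$ gives
\[
\bar K(x_i,x_j)\ge(1-o(1))Z_be^{-\kappa(\delta_i+\delta_j)},
\]
where $\kappa\to(1-\tau)/8$ does not depend on $i$ or $j$. By \eqref{eq:avg} and \eqref{eq:adm},
\begin{equation}\label{eq:total}
\sum_{i,j}K(x_i,x_j)\ge(1-o(1))M^2Z_b .
\end{equation}

For the diagonal, let $(x_i,z)$ be typical. The last inequality of Lemma~\ref{lem:hermite} gives $\tilde K_z(x_i,x_i)\le O(n)L_k\Ex K_z(x_i,X'')$. Here $X''$ has the same $p$ and $r$ as $x_i$ and a uniform direction $u$. Changing $\cos(X'',z)$ within the typical range, with its norm and $u$ fixed, changes $K_z$ by a factor $e^{O(\eta n)}$. A uniform $X'$ of norm $\|x_i\|$ is typical for $z$ with probability at least $(1-c^2)^{n/2}e^{-O(\eta n)}$. Therefore
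\[
\tilde K_z(x_i,x_i)\le e^{O(\eta n)}L_k(1-c^2)^{-n/2}\,\Ex K_z(x_i,X').
\]
Integrating over $z$ gives $K(x_i,x_i)\le e^{O(\eta n)}L_k(1-c^2)^{-n/2}Z_b$. By \eqref{eq:KL} and \eqref{eq:slack}, this is $o(MZ_b)$ if $\eta$ is small enough. Subtracting the at most $M$ diagonal terms from \eqref{eq:total} proves \eqref{eq:goal}. \hfill\IEEEQED

\section{Proof of Lemma~\ref{lem:quantile}}\label{app:quantile}
This is a quantile expansion for the noncentral $t$ distribution, as in~\cite{YKE}. The cotangent of the angle between input and output is $(\sqrt{na}+Z_1)/\chi$. Here $Z_1$ is standard normal, and $\chi$ is an independent chi variable with $n-1$ degrees of freedom. The cotangent is less than $x$ exactly when $x\chi-Z_1>\sqrt{na}$.

Up to $O(1/n)$, the mean, variance and third cumulant of $x\chi-Z_1$ are
\[
x\Bigl(\sqrt n-\frac3{4\sqrt n}\Bigr),\qquad 1+\frac{x^2}2,\qquad\frac{x^3}{4\sqrt n}.
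\]
Taylor expansion of the chi density gives its one-term Edgeworth expansion with relative error $n^{-1}\log^{O(1)}n$ within distance $\log^2n$ of the mean. The remaining probability is at most $e^{-c_4\log^4n}$ for a constant $c_4>0$. After convolution with $Z_1$, we find that the $Q(z)$-quantile $x$ of the cotangent satisfies, uniformly for $|z|\le\log n$,
\[
\sqrt{na}=x\Bigl(\sqrt n-\frac3{4\sqrt n}\Bigr)+z\sqrt{1+\frac{x^2}2}+\frac{x^3(z^2-1)}{12(2+x^2)\sqrt n}+o(n^{-1/2}).
\]
Solving for $x$ gives
\[
x=\sqrt a-z\sqrt{\frac{2+a}{2n}}+\frac{\sqrt a}n\Bigl(\frac34+\frac{z^2}2-\frac{a(z^2-1)}{12(2+a)}\Bigr)+o(1/n).
\]
By \eqref{eq:Omega}, the corresponding quantile of $\imath_a$ is
\[
\frac{n-1}2\log(1+x^2)+\frac12\log\frac{2\pi na}{1+a}+o(1)=F(a,z)+o(1).
\]
This proves the first assertion when $\xi=0$.

In general, truncate $\xi$ at $\pm\log^2n$. The discarded probability is smaller than any power of $n$. Now expand $Q(\zeta(a,s+\xi+o(1)))$ to first order in $\xi$. The second-order term is smaller than the first derivative by a factor $n^{-1/2}\log^{O(1)}n$. Taking expectations proves the first assertion.

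By \eqref{eq:rho}, the density of $\imath_a$ has logarithmic derivative $o(1)$ in the stated range. It is therefore asymptotic to $\Pr[s\le\imath_a<s+1]\sim\varphi(\zeta(a,s))/\sqrt{nV(a)}$. \hfill\IEEEQED

\end{document}
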